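\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\Bb}{\overline B}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{A Nilpotent Lie Group with No \\ Contractible Carnot Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a simply connected nilpotent Lie group with a left invariant Carnot (sub-Riemannian) metric in which no ball, whatever its center and radius, is contractible. Thus Montgomery's question, whether small sub-Riemannian balls are topological balls, has a negative answer even for Lie groups. Our main tool is a way of imposing, on the closed horizontal loops of a group, equations that are not translation invariant.
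\end{abstract}

\section{Introduction}

This paper concerns the shape of Carnot balls in nilpotent Lie groups.

By a \emph{group} we mean a simply connected nilpotent Lie group $G$, together with a Euclidean subspace $D$ of its Lie algebra which generates that algebra. A curve is \emph{horizontal} if it is Lipschitz and tangent to the left translates of $D$. The Carnot distance is the least length of a horizontal curve joining two points. We write $B(r)$, $\Bb(r)$ and $S(r)$ for the open ball, closed ball and sphere of radius $r$ about the identity. All other balls and spheres are translates of these. Recall that $G$ is diffeomorphic to a Euclidean space and that closed balls are compact.

When $G$ is graded and $D$ is its first layer, the dilations show that $\Bb(r)$ is homeomorphic to a Euclidean ball. In general, rescaled balls converge to the ball of a graded group, both as $r\to0$ (Mitchell \cite{Mit}) and as $r\to\infty$ (Pansu \cite{Pan}). It is not clear that the topology survives this approximation, because the distance can fail to be Lipschitz in coordinates along abnormal minimizers. Such minimizers were discovered by Montgomery \cite{Mont1}, and Gol\'e and Karidi \cite{GK} showed that strictly abnormal ones occur in the graded models themselves.

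Montgomery \cite[Section 10.3]{Mont2} posed the following problem for arbitrary Carnot manifolds: \emph{is every sufficiently small ball homeomorphic to a Euclidean ball?} Baryshnikov \cite{Bar} gave a positive answer for 2-step distributions. Rizzi and Rovelli \cite{RR} recently proved it under an index condition on the abnormal minimizers of the graded model. They note that in general small balls are not even known to be contractible.

We show that the answer is negative in the setting that is closest to the graded one. Theorem \ref{main} gives \emph{a nilpotent Lie group in which no ball is contractible}. The structure is homogeneous, hence real analytic and equiregular, and the failure occurs at every point and for every radius. In particular neither Mitchell's limit nor Pansu's determines the homotopy type of the balls that converge to it.

The idea is to find a closed horizontal loop that cannot be shortened, and whose two halves reach the boundary of a ball and meet there. In a group, three difficulties arise.
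\begin{enumerate}
\item The base point can slide along the loop, so \emph{every} half of the loop should be nearly minimizing. We produce such a loop in Section \ref{Scurve}.
\item The usual way to confine a curve to a set $\{F=0\}$ is to require that $\int F^2\theta=0$, where $\theta$ is a 1-form that is positive along the curve. This device comes from \cite{Mont1} and Liu and Sussmann \cite{LS}, and underlies the nonsmooth minimizers of \cite{CJM,RSS,CLN}. But translates of closed loops are closed, so a group cannot impose this condition on its loops. In Section \ref{Sgroup} we restore translation invariance by adding iterated integrals that are small compared with $\int F^2$. This is the main new step.
\item Finitely many polynomial conditions must single out infinitely many sizes of loop. We tie the size of the loop to a winding number.
\end{enumerate}
We have made no effort to keep the dimension or the step small.

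\section{Polynomial forms and a closed curve}\label{Scurve}

\subsection{Adding integrals to a group}

The following lifting construction is standard; compare \cite{RSS}. Polynomials on a group are taken in exponential coordinates.

\begin{lemma}\label{ext}
Let $N$ be a group and $\mathcal A$ a set of polynomial 1-forms on $N$ of bounded degree. There is a group $N(\mathcal A)$, with a homomorphism onto $N$ that is an isometry between the distributions, with the following property. A horizontal loop $\gamma$ in $N$ lifts to a closed loop if and only if $\oint_{g\gamma}A=0$ for all $g\in N$ and $A\in\mathcal A$.

For horizontal curves $\gamma$ from the identity, $\int_\gamma A$ is a polynomial function $P_A$ of the endpoint of the lift, and
\begin{equation}\label{prim}
P_A(gx)=P_A(g)+P_{L_g^*A}(x).
\end{equation}
\end{lemma}

\begin{proof}
The left translates of $\mathcal A$ span a finite dimensional space $V$. The action $(g\omega)(A)=\omega(L_g^*A)$ of $N$ on $V^*$ is polynomial, hence unipotent, so $V^*\rtimes N$ is nilpotent. Lift $e\in D$ to the vector $(A\mapsto A(e),\,e)$, and let $N(\mathcal A)$ be the connected subgroup that these vectors generate. It is closed and simply connected. The lift of $\gamma$ is $s\mapsto(A\mapsto\int_{\gamma|[0,s]}A,\ \gamma(s))$, and the assertions follow.
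\end{proof}

\subsection{The curve and its two halves}

In $\C^M$ consider the curve and the polynomials
\[
\Gamma(s)=(e^{is},e^{2is},\dots,e^{Mis}),\qquad
F_0=|z_1|^2-1,\qquad F_k=z_{k+1}-z_1z_k\quad(1\le k<M).
\]
The common zero set of $\F_1=(F_0,\dots,F_{M-1})$ is $\Gamma$. We scale the standard metric so that $|\Gamma'|=1$. The two halves of $\Gamma$ are $\alpha(s)=\Gamma(s)$ and $\beta(s)=\Gamma(-s)$, $0\le s\le\pi$. Complex conjugation exchanges them. The rotations $R_\sigma z=(e^{ik\sigma}z_k)_k$ move $\Gamma$ along itself and preserve each $|F_k|$.

Call a polynomial 1-form \emph{null} if its integral over $c+\tau\Gamma$ vanishes for all $c\in\C^M$ and $\tau>0$. A null form has the same integral over $\alpha$ and $\beta$.

Real trigonometric polynomials whose frequencies exceed a given number are dense in $C[0,\pi]$. Indeed, a measure on $[0,\pi]$ that annihilates them is a trigonometric polynomial vanishing on $(\pi,2\pi)$. So there are two trigonometric polynomials that are $\ge1$ on $[0,\pi]$, with frequencies in $[3,M_1]$ and in $[M_1+3,M_2]$ respectively. We fix $M\ge\max(M_2,1500)$.

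For each $k$, one of these two polynomials avoids the frequencies $1,2,k-1,k,k+1$. Write it as $\vartheta_k^+(\Gamma'(s))$, where $\vartheta_k^+$ is a constant real 1-form. Let $\vartheta_k^-$ be the pull-back of $\vartheta_k^+$ by conjugation. Then
\[
\vartheta_k^+(\alpha')\ge1,\qquad\vartheta_k^-(\beta')\ge1 .
\]
The function $|F_k(c+\tau\Gamma(s))|^2$ contains only the frequency $0$ and the avoided frequencies. Hence the forms $\omega^\pm=\sum_k|F_k|^2\vartheta_k^\pm$ are null.

\begin{lemma}\label{coarse}
For every $\eps_0>0$ there are finitely many null forms $A_i$ and an $\eps_1\in(0,1)$ with the following property. If $z:[0,\pi]\to\C^M$ satisfies
\begin{equation}\label{near}
z(0)=\Gamma(0),\qquad |z'|\le1+\eps_1,\qquad\Big|\int_zA_i-\int_\alpha A_i\Big|<\eps_1\ \text{ for all }i,
\end{equation}
then $z$ is within $\eps_0$ of $\alpha$ or of $\beta$ in the $H^1$ norm.
\end{lemma}

\begin{proof}
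Suppose not, and exhaust a countable basis of the null forms while $\eps_1\to0$. A subsequence of the offending curves converges uniformly to a curve $z$ with $|z'|\le1$, over which every null form has the same integral as over $\alpha$. It suffices to show that $z=\alpha$ or $z=\beta$, since the bound on the speeds then gives convergence in $H^1$.

Write $z=(x,w)$, where $x$ consists of the coordinates of even index and $w$ of those of odd index. Along $\Gamma$ these have constant speeds $\lambda$ and $\mu$, with $\lambda^2+\mu^2=1$. The forms $dx_k$ are null, so $x$ is a closed curve.

The shift $s\mapsto s+\pi$ preserves the even part of $\Gamma$ and changes the sign of the odd part. So $P(x)\,dw_k$ is null for every polynomial $P$. It follows that the push-forward under $x$ of the vector measure $w'ds$ is the same for $z$, for $\alpha$ and for $\beta$. This measure has total variation $\pi\mu$, and its support is the even part of $\Gamma$, an embedded circle of length $\pi\lambda$. Hence $\int|w'|\ge\pi\mu$, and $x$ covers that circle, so $\int|x'|\ge\pi\lambda$.

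Since $\lambda|x'|+\mu|w'|\le|z'|\le1$, equality holds throughout and $|x'|=\lambda$. Thus $x$ runs exactly once around the circle, at constant speed, as it does along $\alpha$ or along $\beta$. It is injective on $(0,\pi)$, so the push-forward determines $w'$.
\end{proof}

\subsection{Local inequalities}

We call a constant \emph{absolute} if it depends only on $M$ and the forms $\vartheta_k^\pm$. The letter $C$ always denotes an absolute constant.

Let $z:[0,L]\to\C^M$, with $L=\pi$ or $2\pi$, stay in a small neighborhood of $\Gamma$ and satisfy $|z'|\le2$. Let $\varphi$ be a continuous branch of $\arg z_1$, and put
\[
\nu=z-\Gamma(\varphi),\qquad \eps=\|z'-\Gamma'(\varphi(0)+\cdot)\|_2 .
\]
Norms of polynomials such as $\F_1$ are taken along the curve. Induction on the coordinate shows that $|\nu|$ and $|\F_1|$ are comparable. Since $\F_1$ is Lipschitz along the curve,
\begin{equation}\label{peak}
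\|\F_1\|_\infty^3\le C\|\F_1\|_2^2 .
\end{equation}
We also have
\begin{equation}\label{cal}
C^{-1}\eps^2\le\int_0^L(|z'|^2+1)\,ds-2\big[\varphi+\langle\Gamma'(\varphi),\nu\rangle\big]_0^L+C\|\F_1\|_2 .
\end{equation}
To see this, integrate the identity
\[
|z'-\Gamma'(\varphi)|^2=|z'|^2+1-2\varphi'-2\langle\Gamma'(\varphi),\nu'\rangle,
\]
treating the last term by parts. Then observe that $|\varphi'-1|\le C(|z'-\Gamma'(\varphi)|+|\nu|)$, so that $\eps\le C(\|z'-\Gamma'(\varphi)\|_2+\|\nu\|_2)$.

The next lemma follows the argument of \cite{LS} for regular abnormal extremals.

\begin{lemma}\label{half}
Let $\eps_0$ be small enough, and let $z$ satisfy (\ref{near}) and be close to $\alpha$. If $|z(\pi)-\Gamma(\pi)|\le\rho$ and $|\int_z\omega^+|\le\rho^2$, then
\[
C^{-1}\|z'-\alpha'\|_2^2\le\int_0^\pi|z'|^2ds-\pi+C\rho .
\]
The same holds with $\beta$ and $\omega^-$.
\end{lemma}

\begin{proof}
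We have $\vartheta_k^+(z')\ge\frac12-C|z'-\alpha'|^2$. Hence $\frac12\|\F_1\|_2^2\le\rho^2+C\eps^2\|\F_1\|_\infty^2$. By (\ref{peak}) and Young's inequality, $\|\F_1\|_2\le C(\rho+\eps^3)$. The bracket in (\ref{cal}) is within $C\rho$ of $\pi$, and the term $C\eps^3$ is absorbed on the left.
\end{proof}

We now fix $\eps_0$, and with it $\eps_1$ and the $A_i$. We take $\eps_0$ so small that the two cases of Lemma \ref{coarse} are distinguished by the sign of
\[
\operatorname{area}(z)=\tfrac12\Im\int\overline{(z_1-z_1(0))}\,dz_1,
\]
which equals $\pi/2$ for $\alpha$ and $-\pi/2$ for $\beta$.

\section{Noncontractible balls in nilpotent Lie groups}

\begin{theorem}\label{main}
There is a simply connected nilpotent Lie group $G$ with a left invariant Carnot metric such that, for every $r>0$, the balls $B(r)$ and $\Bb(r)$ have nonzero integral homology in some positive degree, and $S(r)$ is not homotopy equivalent to $S^{\dim G-1}$.
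\end{theorem}

The theorem rests on the following proposition, whose proof occupies Sections \ref{Sgroup} and \ref{Sloops}. The case $p=1$ concerns small balls, and the case $p=-3$ large ones.

\begin{prop}\label{key}
Let $p\in\{1,-3\}$ and $0<\kappa<1$. Put $r_n=\pi n^{-1/p}$ and $\eta_n=n^{-40}$. There is a group $G_p$ in which, for every large integer $n$, there exist
\begin{enumerate}
\item a continuous map $\psi_n:\Bb(r_n(1+\eta_n))\to S^1$ that equals $1$ on $\Bb(r_n(1-\kappa\eta_n))$;
\item a loop $\gamma_n$ in $\Bb(r_n(1+\kappa\eta_n))$ on which $\psi_n$ has degree one.
\end{enumerate}
\end{prop}

To fill the gaps between these radii we take products, and use a routine application of the circle method.

\begin{lemma}\label{waring}
Let $\chi\in\{-2,2/3\}$. There are an integer $K$ and a nondegenerate interval $I\subset(0,\infty)$ such that, for all large $N$, every subinterval of $I$ of length $N^{-41}$ contains a sum $\sum_{j=1}^K(n_j/N)^\chi$ with integers $N<n_j\le2N$.
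\end{lemma}

\begin{proof}
Let $f(x)=\zeta(x/N)^\chi$ and $\phi_N(\zeta)=N^{-1}\sum_{N<n\le2N}e^{2\pi if(n)}$. We use two classical bounds for such sums.

If $f'$ is monotone and $\lambda\le|f'|\le\frac12$, the sum is $O(1/\lambda)$ \cite[Theorem 2.1]{GrK}. So $\phi_N(\zeta)=O(1/|\zeta|)$ for $|\zeta|\le N/4$.

If $|f^{(j)}|$ is comparable to $\lambda$, with $j\ge2$ and $Q=2^{j-1}$, the sum is
\[
O\big(N\lambda^{1/(2Q-2)}+N^{1-2/Q}\lambda^{-1/(2Q-2)}\big)
\]
\cite[Theorems 5.9, 5.11, 5.13]{Tit}. Choose $j$ so that $\lambda=|\zeta|N^{-j}$ lies in $[N^{-3/2},N^{-1/2}]$. This gives $\phi_N(\zeta)=O(N^{-\delta})$ for $N/4\le|\zeta|\le N^{42}$, with a fixed $\delta>0$.

Take $K>2+42/\delta$. Let $g\ge0$ be smooth, even, supported in $(-\frac12,\frac12)$ and of integral one. Then
\[
N^{41-K}\sum_{n_1,\dots,n_K}g\Big(N^{41}\Big(\sum_j(n_j/N)^\chi-x\Big)\Big)
=\int\phi_N(\zeta)^K\,\hat g(\zeta N^{-41})\,e^{-2\pi i\zeta x}d\zeta .
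\]
The range $|\zeta|\ge N/4$ contributes $o(1)$, by the second bound and the rapid decay of $\hat g$. By dominated convergence, the rest tends uniformly in $x$ to the density of a sum of $K$ independent copies of $V^\chi$, where $V$ is uniform on $[1,2]$. This density is continuous, so it has a positive lower bound on some interval $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\chi=-2/p$, take $K$ from Lemma \ref{waring}, and apply Proposition \ref{key} with $\kappa=2^{-45}/K$. In the product $(G_p)^K$ the squared distance is the sum of the squared distances in the factors.

Let $r$ be small if $p=1$, and large if $p=-3$. Choose $N$ so that $r^2/(\pi^2N^\chi)$ is near the midpoint of $I$, and put $w=2^{-42}\pi^2N^{\chi-40}$. For $N<n\le2N$ we have $w\le r_n^2\eta_n\le2^{42}w$. The lemma gives $n_1,\dots,n_K$ in this range with
\[
w/2<r^2-\sum_jr_{n_j}^2<w .
\]
The left inequality shows that the torus $\gamma_{n_1}\times\dots\times\gamma_{n_K}$ lies in $B(r)$. The right inequality shows that $\Bb(r)$ is covered by two closed sets. On the first, some component lies in the corresponding ball $\Bb(r_{n_j}(1-\kappa\eta_{n_j}))$. On the second, every component lies in the domain of $\psi_{n_j}$.

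Map the second set to the smash product $S^1\wedge\dots\wedge S^1=S^K$ by $\psi_{n_1}\wedge\dots\wedge\psi_{n_K}$, and map the first to the base point. The definitions agree on the overlap, and the resulting map has degree one on the torus. So $H_K(B(r))$ and $H_K(\Bb(r))$ are nonzero.

We have obtained a group that works for all $r\le r_0$, and another that works for all large $r$. Rescale the second so that it works for all $r\ge r_0$, and let $G$ be the product of the two. A ball of $G$ retracts onto the ball of the same radius in either factor. So it has nonzero homology in some degree $K$ with $1\le K\le\dim G-2$.

Finally, $B(r)$ is open and closed in $G\setminus S(r)$. By Alexander duality, $S(r)$ has nonzero \v Cech cohomology in degree $\dim G-K-1$.
\end{proof}

\noindent{\bf Remarks}
\begin{enumerate}
\item The group $G_1$ has arbitrarily small balls that are not simply connected.
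\item Our groups are obtained from an abelian group by Lemma \ref{ext}. So $D$ is complementary to the derived algebra, as in \cite{GK}. The only property of the graded case that is lost is the grading itself.
\end{enumerate}

\section{Construction of the group}\label{Sgroup}

Fix $p$ and $\kappa$. For large $n$ we write
\[
t=n^{-1/p},\qquad\eta=n^{-40},\qquad a=1+20p,\qquad b=1+22p,
\]
so that $t^a=t\,n^{-20}$ and $t^b=t\,n^{-22}$.

\subsection{Transforms}

We add a complex variable $y$. On $Z=\C^M\times\C$ put
\[
\Gamma_n(s)=(\Gamma(s),e^{ins}),\qquad\delta_\tau(z,y)=(\tau z,\tau^by),\qquad F_*=|y|^2-1,
\]
and let $\F_2=(\F_1,F_*,yF_*)$. We study the loops $c+\delta_\tau\Gamma_n$, where $c=(c_1,\dots,c_M,c_*)\in Z$ and $\tau>0$.

Let $T=\tau^b$. Let $\mathcal R$ be the real algebra generated by $\tau$, $T$ and the real coordinates of $c$, and let $o$ be the point $(c,\tau)=(0,1)$. If $p=-3$ then $\tau$ is invertible in $\mathcal R$, so the divisibility statements below hold trivially. We speak of two \emph{systems}. System 1 has the equations $\F_1$ and the variables $c_1,\dots,c_M,\tau$. System 2 has the equations $\F_2$ and all the variables.

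A polynomial $P$ on $Z$ has a finite expansion
\[
P(c+\delta_\tau\Gamma_n(s))=\sum_{j,m}P_{j,m}(c,\tau)\,e^{i(jn+m)s},
\]
whose coefficients do not depend on $n$. We shall use the following ones:
\begin{equation}\label{coef}
\begin{gathered}
(F_0)_{0,-1}=\tau c_1,\qquad (F_k)_{0,0}=c_{k+1}-c_1c_k,\qquad (F_1)_{0,2}=\tau-\tau^2,\\
(F_*)_{0,0}=f:=|c_*|^2+T^2-1,\qquad (F_*)_{-1,0}=Tc_*,\\
(yF_*)_{0,0}=c_*f+T^2c_*,\qquad (yF_*)_{1,0}=Tf+T|c_*|^2 .
\end{gathered}
\end{equation}

Let $A$ be a real polynomial 1-form on $Z$ that does not contain $dy$ or $d\bar y$. Its \emph{transform} $\hat A\in\mathcal R$ is its integral over $c+\delta_\tau\Gamma_n$, which is independent of $n$ for large $n$. As before, $A$ is null if $\hat A=0$. The forms $F_*^2\,dz_l$ are null. So are the forms $F\,dz_2$ for $F$ in $\F_2$, since $F_{0,-2}=0$. Complex forms always stand for their real and imaginary parts.

The form $\theta_l=\Re(\bar z_1^{\,l}dz_l/(il))$ satisfies $\theta_l(\Gamma')=1$. For $F=F_k$ with $k\ge1$ put $\theta_F=\theta_l$, where $l\in\{300,900,1500\}$ is at distance at least $250$ from both $k$ and $2k$. For the other $F$ in $\F_2$ put $\theta_F=\theta_{300}$. Then:
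\begin{equation}\label{div}
\text{the transforms of }\ \theta_{300},\ \ |F|^2\theta_F,\ \ Fz_1^m\theta_F,\ \ F\bar z_1^{\,m}\theta_F\ \text{ are divisible by }\tau^{200}.
\end{equation}
Indeed, in any monomial of these forms, the variables $z_k,z_{k+1}$ other than $z_1$ contribute a frequency within $2$ of $0$, $\pm k$ or $\pm2k$. To cancel the frequency $\pm l$ one needs at least $248$ oscillating factors from $z_1$ or $\bar z_1$, and each of them carries a factor $\tau$.

Put $W_i=\sum_{F\in\F_i}|F|^2\theta_F$. The function $\hat W_1$ has a critical point at $o$, with value zero. Its quadratic part is the squared $L^2$ norm of the linearization of $\F_1(c+\tau\Gamma)$, which is positive definite by (\ref{coef}).

The \emph{gauge forms} of system 1 are the Lie derivatives of $W_1$ along the real coordinate fields and the radial field of $\C^M$. The gauge forms of system 2 are these, together with $yF_*\theta_{300}$. Their transforms are divisible by $\tau^{200}$ and vanish at $o$. By the previous paragraph and (\ref{coef}), their differentials at $o$ form a basis of the covectors in the variables of the system.

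\subsection{Correctors}

A \emph{sensor} is a real function along curves in $Z$, of one of two kinds. A \emph{polynomial sensor} is a real polynomial on $Z$. An \emph{integral sensor} of system $i$ is the real or imaginary part of $\int_0^sF\,dz_2$, with $F$ in $\F_i$.

Along $c+\delta_\tau\Gamma_n$ a sensor is a combination of the exponentials $e^{i(jn+m)s}$, where $(j,m)$ ranges over a fixed finite symmetric set containing $(0,0)$. Its \emph{readings} are the real and imaginary parts of the coefficients. For an integral sensor we admit only the coefficients with $j=0$ and $m\neq0$. Readings belong to $\mathcal R$ and do not depend on $n$.

Given sensors $\rho_1,\dots,\rho_k$ with $k\ge2$, introduce new real variables $\xi_1,\dots,\xi_k$, and put $B_i(s)=\int_0^s\rho_i\,d\xi_i$. A \emph{corrector} is a constant multiple of $\oint B_1\cdots B_{k-1}\,dB_k$.

\begin{lemma}\label{corr}
Let $f_i$ be a reading of $\rho_i$, and let $\lambda\in\R$ and $\epsilon>0$. There is a corrector, and there are for each large $n$ periodic functions $\xi_i(s)$ with $\xi_i(0)=0$ and $|\xi_i'|\le\epsilon$, with the following property. Along each loop $(c+\delta_\tau\Gamma_n,\tau^a\xi)$, the $B_i$ are periodic and the corrector equals $\lambda\tau^{ka}f_1\cdots f_k$. This remains true if arbitrary constants are added to the integral sensors and to the $B_i$.
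\end{lemma}

\begin{proof}
On a fixed interval, the Gram matrix of the exponentials $e^{i(jn+m)s}$ has an invertible limit as $n\to\infty$. So on that interval there is a real function, bounded independently of $n$, whose moments are those that extract the reading $f_i$. If $\xi_i'$ equals this function, then $B_i$ increases by $\tau^af_i$ over the interval, for all $c$ and $\tau$. The increase of $\xi_i$ itself does not depend on the interval, and it is zero for an integral sensor.

Perform such moves and their negatives on disjoint intervals, one variable at a time. Let $(B_1,\dots,B_{k-1})$ visit all the vertices of the box with sides $\tau^af_i$, and return to the origin. At each vertex move $B_k$ once by $\pm\tau^af_k$, the sign alternating between adjacent vertices. The integral is then the mixed difference of $\tau^af_kB_1\cdots B_{k-1}$ over the box, which is $\tau^{ka}f_1\cdots f_k$ whatever constants are added. Each variable makes equally many moves of each sign, so everything is periodic. Finally, multiply the $\xi_i$ by a small constant and adjust the coefficient of the corrector.
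\end{proof}

\begin{lemma}\label{ideal}
Let $\Psi\in\mathcal R$ depend only on the variables of system $i$, vanish at $o$, and be divisible by $\tau^{200}$. Then $\Psi$ is a linear combination of transforms of gauge forms of system $i$ and of products $\tau^{4a}f_1f_2f_3f_4$. Here $f_1,f_2$ are readings of integral sensors of system $i$, and $f_3,f_4$ are readings of polynomial sensors.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the ideal generated by $\tau-1$ and the coordinates of $c$ that belong to the system. After subtracting transforms of gauge forms, we may assume that $\Psi\in\tau^{200}\mathfrak m^2$.

Let $\mathfrak j$ be the ideal generated by the readings of the integral sensors. It contains the real and imaginary parts of $\tau F_{0,m}$ for $F$ in $\F_i$. By (\ref{coef}) it contains $\tau^2(\tau-1)$ and all the $\tau^2c_k$, and for $i=2$ also $\tau T^2c_*$. Thus $\tau^{47}\mathfrak m\subset\mathfrak j$, and $\Psi\in\tau^{4a}\mathfrak j^2$.

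It remains to see that $\mathcal R$ is spanned by products of two readings of polynomial sensors. Up to a constant, $\tau^mT^j$ is a reading of $\Re(z_1^my^j)$. For a real polynomial $P$, the reading $P_{0,0}$ equals $P(c)$ plus terms of lower degree in $c$. Induction on that degree finishes the proof.
\end{proof}

\subsection{The conditions on closed loops}

Let $\xi\in\R^e$ collect the variables of all the correctors that we are about to use; each corrector has its own. A \emph{gauge} is a pair $(c,t')\in Z\times(0,\infty)$. To view a curve $(z,y,\xi)$ in this gauge is to replace it by
\[
\big(c+\delta_{1/t'}(z,y),\ \xi/t'^{\,a}\big).
\]
The \emph{model loop} is $\big(\delta_t(\Gamma_n(s)-\Gamma_n(0)),\,t^a\xi(s)\big)$, with $\xi(s)$ from Lemma \ref{corr}. In any gauge it has the form $(c+\delta_\tau\Gamma_n,\tau^a\xi)$ for some $c$, with $\tau=t/t'$.

Let $J$ be an integer, to be chosen in Lemma \ref{force}. For a loop viewed in a gauge, consider the quantities
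\begin{align}
&\oint W_1,\quad\oint W_2; \tag{C1}\\
&\oint Fz_1^m\theta_F,\quad\oint F\bar z_1^{\,m}\theta_F\qquad(F\text{ in }\F_2,\ 0\le m\le J); \tag{C2}\\
&t'^{\,p}\oint(1-F_*+F_*^2)\Im(\bar y\,dy)-\oint\theta_{300}. \tag{C3}
\end{align}
We \emph{complete} each of them, by subtracting correctors and integrals of gauge forms, so that it vanishes on the model loop in every gauge, for all large $n$. For (C1) and (C2) this is possible by (\ref{div}) and Lemmas \ref{corr} and \ref{ideal}. We use system 1 for $W_1$ and for $F$ in $\F_1$, and system 2 otherwise.

The first form in (C3) equals $(1+F_*^3)\,d\arg y$. Its differential is $6F_*^2$ times the area form. We integrate this over the disc with center $c_*$ and radius $T$, and use $t'^{\,p}n=\tau^{-p}$. The value of (C3) on the model loop is then
\[
2\pi\tau^{2b-p}R-\hat\theta_{300},\qquad R=3f^2+3|Tc_*|^2-3fT^2+T^4 .
\]
It is independent of $n$ and vanishes at $o$. If $p=-3$, Lemma \ref{ideal} applies at once.

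If $p=1$, we first remove the terms of low order in $\tau$. Let $\mathcal S$ be the $\R[\tau]$-module generated by $f$, $T\Re c_*$, $T\Im c_*$ and $T|c_*|^2$. By (\ref{coef}), its elements vanish at $o$ and are linear combinations of readings of the real and imaginary parts of $F_*z_1^m$ and $yF_*z_1^m$. It contains $T^2-T^4=T^2|c_*|^2-T^2f$, hence also $T^2-T^{200}$. So, modulo $\tau^{200}$, $R$ is a sum of products of two elements of $\mathcal S$. Since $2b-p\ge2a$, correctors with $k=2$, both of whose sensors are multiples of $F_*$, remove these products. Lemma \ref{ideal} applies to what remains.

We now define $G_p$. Start with the abelian group $Z\times\R^e$, and apply Lemma \ref{ext} three times, to the following forms taken in all gauges.
\begin{enumerate}
\item The null forms $A_i$, $\omega^\pm$, $F_*^2dz_l$ and $F\,dz_2$, and the pull-backs of $A_i$ and $\omega^\pm$ by the rotations $R_\sigma$. The integral sensors become polynomial functions.
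\item The forms $\rho_i\,d\xi_i$. The $B_i$ become polynomial functions.
\item The forms whose integrals are the completed quantities (C1)--(C3).
\end{enumerate}
On a closed horizontal loop at the identity of $G_p$, the completed quantities vanish in every gauge.

By (\ref{prim}), a left translation only changes the gauge and adds constants to the integral sensors and to the $B_i$. So, by Lemma \ref{corr}, the model loop lifts to a closed loop $\gamma_n$ in $G_p$.

We choose the correctors for (C1) before $J$, so that their variables contribute at most $\kappa/2$ to $|\xi'|^2$ on the model. After $J$ is chosen, we do the same for all the remaining correctors. For large $n$ the speed of $\gamma_n$ is then at most
\begin{equation}\label{speed}
t\,(1+n^{-42}+\kappa\eta)^{1/2}\le t(1+\kappa\eta).
\end{equation}

\begin{lemma}\label{force}
Given $E>0$, one can choose $J$ so that the following holds. Consider a closed horizontal loop at the identity of $G_p$, parameterized on $[0,2\pi]$. Suppose that, viewed in some gauge, it satisfies:
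\begin{enumerate}
\item the integrals of all gauge forms vanish;
\item $|z'|\le2$ and $\|\xi'\|_2\le E$;
\item $\|F_*\|_\infty$ and $\|z-\Gamma(\sigma+\cdot)\|_{H^1}$ are sufficiently small, where $\sigma=\varphi(0)$.
\end{enumerate}
Then $\|\F_i\|_2\le C\eps\|\F_i\|_\infty$ for $i=1,2$, where $\eps=\|z'-\Gamma'(\sigma+\cdot)\|_2$ and $C$ is absolute.
\end{lemma}

\begin{proof}
Let $X=\|\F_i\|_2$, and let $Y$ be the largest uniform norm of an integral sensor of system $i$. Then $Y\le CX$. The loop is bounded in $Z$, and $\xi$ has bounded variation. So the correctors that come from Lemma \ref{ideal} for system $i$ are $O(Y^2)$. Those of $\oint W_i$ add up to at most $C_*Y^2$, where $C_*$ depends on $E$ but \emph{not on $J$}.

Write $o(1)$ for a quantity that tends to zero with those in assumption 3, when $J$ is fixed. In particular $X=o(1)$. The function $z_1^m\theta_F(z')$ differs from $e^{im(\sigma+s)}$ by $o(1)$ in $L^2$. So (C2) shows that, for $F$ in $\F_i$, the Fourier coefficients of $F$ of order at most $J$ are $o(1)X$.

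The Fourier series of $e^{2is}1_{[0,s_0]}(s)$ has a tail beyond order $J$ of $L^2$ norm at most $CJ^{-1/2}$, uniformly in $s_0$. Therefore
\[
Y\le(CJ^{-1/2}+o(1))X .
\]
Choose $J$ so large that this implies $C_*Y^2\le X^2/4$. Since $\theta_F(z')\ge\frac12-C|z'-\Gamma'(\sigma+s)|^2$, condition (C1) gives
\[
\tfrac12X^2-C\eps^2\|\F_i\|_\infty^2\le\oint W_i\le\tfrac14X^2 . \qedhere
\]
\end{proof}

\section{Essential loops in balls}\label{Sloops}

In this section we prove Proposition \ref{key}. Let $\Lambda\ge1$ be an absolute constant, to be specified at the end. It determines the number $E$ in Step 2 below, and hence $J$ and the group. Constants in $O(\cdot)$ may depend on all of these, but not on $n$ or on the curves.

For a horizontal curve $(z,y,\xi)$ from the identity, parameterized on $[0,\pi]$, put $z^\sigma=\Gamma(0)+R_{-\sigma}z/t$. Consider the conditions
\begin{align}
&\Big|\int_{z^\sigma}A_i-\int_\alpha A_i\Big|<\eps_1\quad\text{for all }i; \tag{U1}\\
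&|z^\sigma(\pi)-\Gamma(\pi)|<\Lambda\eta,\qquad\Big|\int_{z^\sigma}\omega^\pm\Big|<(\Lambda\eta)^2; \tag{U2}\\
&|y_0|<3,\qquad\Big|\int F_*(y_0+y/t^b)^2\,\vartheta_0^\pm(dz^\sigma)\Big|<n^{-6}. \tag{U3}
\end{align}
By the first step in the construction of $G_p$, the left sides are continuous functions of $\sigma$, $y_0$ and the endpoint of the curve. Let $U\subset G_p$ be the open set of endpoints for which all the conditions hold for some $\sigma\in\R$ and $y_0\in\C$. Let $U'\subset U$ be the closed set obtained by halving the right sides and allowing equality. The set $U$ contains $\gamma_n(\pi)$, with $\sigma=0$ and $y_0=1$. It does not contain the identity.

Let $\Omega_\pm(r)$ be the set of points of $U$ reached by a horizontal curve of speed at most $r/\pi$ with $\pm\operatorname{area}(z)\ge0$. By the Arzel\`a--Ascoli theorem these sets are closed in $U$. Their union is $\Bb(r)\cap U$. Put $r^+=\pi t(1+\eta)$ and $r^-=\pi t(1-\kappa\eta)$. The essential point is the next lemma, which we prove after deducing the proposition from it.

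\begin{lemma}\label{neck}
For large $n$ we have $\Omega_+(r^+)\cap\Omega_-(r^+)\subset U'$ and $\Omega_+(r^-)\cap\Omega_-(r^-)=\emptyset$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{key}]
Choose a continuous function $h:G_p\to[0,1]$ that is supported in $U$ and equals $1$ on the compact set $U'\cap\Bb(r^+)$. On $\Bb(r^+)$ define $\psi=e^{\pm i\pi h}$ on $\Omega_\pm(r^+)$, and $\psi=1$ outside $U$. By Lemma \ref{neck} both formulas give $-1$ where both apply, so $\psi$ is well defined and continuous.

By (\ref{speed}), $\gamma_n$ lies in $\Bb(\pi t(1+\kappa\eta))$. Traverse its two halves starting from the identity. Initial arcs of the first have nonnegative area, and initial arcs of the second have nonpositive area. So the argument of $\psi$ goes from $0$ to $\pi$ along the first half, and from $0$ to $-\pi$ along the second. Thus $\psi$ has degree one on $\gamma_n$.

On $\Bb(r^-)$, the function equal to $\pm\pi h$ on $\Omega_\pm(r^-)$ and to $0$ outside $U$ is a continuous argument of $\psi$, because the two sets are disjoint. Extend it to a continuous real function $g$ on $\Bb(r^+)$, and put $\psi_n=\psi e^{-ig}$.
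\end{proof}

\begin{proof}[Proof of Lemma \ref{neck}]
Let $u$ and $v$ be horizontal curves of speed at most $t(1+\eta)$ with the same endpoint $q\in U$. Suppose that $u$ has nonnegative area and $v$ has nonpositive area. Take $\sigma$ and $y_0$ as in (U1)--(U3). Following $u$, and then $v$ backwards, gives a closed loop $(z,y,\xi)$ on $[0,2\pi]$.

\medskip\noindent\emph{Step 1: first bounds.} By (U1) and Lemma \ref{coarse}, $z^\sigma$ is close to $\alpha$ for $u$, and close to $\beta$ for $v$. Apply Lemma \ref{half} to each, with $\rho=\Lambda\eta$. It shows that the loop $\Gamma(\sigma)+z/t$ is within $O(n^{-20})$ of $\Gamma(\sigma+\cdot)$ in $H^1$. It also shows that $\oint|z'|^2\ge t^2(2\pi-C\Lambda\eta)$. The bound on the speed leaves an energy of at most $C\Lambda\eta t^2$ for $y$ and $\xi$. Hence
\begin{equation}\label{aux}
\|\xi'/t^a\|_2\le C\sqrt\Lambda,\qquad\|y'/t^b\|_2=O(n^2).
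\end{equation}
In particular $F_*(y_0+y/t^b)^2=O(n^8)$. In (U3), use the sign $+$ along $u$ and the sign $-$ along $v$, and replace $dz^\sigma$ by $d\alpha$ and $d\beta$ respectively. The error is $O(n^{-12})$. Thus $\|F_*(y_0+y/t^b)\|_2=O(n^{-3})$ on the loop.

\medskip\noindent\emph{Step 2: choice of gauge.} The integral of $W_1$ over $c+\tau(\Gamma(\sigma)+z/t)$ is a polynomial in $(c_1,\dots,c_M,\tau)$. Its coefficients differ from those of $\hat W_1$ by $O(n^{-20})$. Since $o$ is a nondegenerate critical point of $\hat W_1$, this polynomial has a critical point within $O(n^{-20})$ of $o$. That point fixes the translation of $z$ and the scale
\begin{equation}\label{rough}
t'=t\,(1+O(n^{-20})),
\end{equation}
and it makes the integrals of the gauge forms of system 1 vanish.

Next choose $c_*\in\C$ to minimize $\oint F_*^2\theta_{300}$. Note that $\theta_{300}(z')=1+O(n^{-20})$ in $L^2$. By (\ref{aux}) the minimum is attained, at a point with $c_*=O(n^2)$. By Step 1 the minimum is at most $O(n^{-6})$. Differentiating in $c_*$ gives $\oint yF_*\theta_{300}=0$.

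From now on we view the loop in this gauge. Replacing $\theta_{300}$ by $ds$ again costs $O(n^{-12})$, so $\|F_*\|_2=O(n^{-3})$. We use the inequality
\begin{equation}\label{sob}
\|g\|_\infty^2\le\|g\|_2^2+2\|g\|_2\|g'\|_2 .
\end{equation}
It gives $\|F_*\|_\infty^2=O(n^{-1})(1+\|y\|_\infty)$. Since $|y|^2=1+F_*$, we get $\|F_*\|_\infty=o(1)$. So for large $n$ Lemma \ref{force} applies, with $E=C\sqrt\Lambda$ and $\eps=O(n^{-20})$.

For $i=1$ we combine it with (\ref{peak}):
\begin{equation}\label{F1}
\|\F_1\|_\infty\le C\eps^2,\qquad\|\F_1\|_2\le C\eps^3=O(n^{-60}).
\end{equation}
For $i=2$ we combine it with (\ref{sob}) and $\|\F_2'\|_2=O(n^2)$:
\begin{equation}\label{F2}
\|\F_2\|_\infty=O(n^{-18}),\qquad\|\F_2\|_2=O(n^{-38}).
\end{equation}

\medskip\noindent\emph{Step 3: the size of the loop.} Let $n'$ be the winding number of $y$ about $0$. By (\ref{aux}) and (\ref{F2}),
\[
\oint(1+F_*^3)\,d\arg y=2\pi n'+O(n^{-52}).
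\]
Stokes' theorem for the linear homotopy from $z$ to $\Gamma(\varphi)$ gives
\[
\oint\theta_{300}=2\pi+O(\|\nu\|_1)=2\pi+O(n^{-60}).
\]
Each corrector of (C3) has two sensors that are integral sensors or multiples of $F_*$. So it is $O(\|\F_2\|_2^2)=O(n^{-76})$. Condition (C3) therefore reads
\[
t'^{\,p}\,\big(n'+O(n^{-52})\big)=1+O(n^{-60}).
\]
Since $t^p=1/n$, (\ref{rough}) gives $n'=n+O(n^{-19})$. Both are integers, so $n'=n$. The same equation now improves (\ref{rough}) to
\begin{equation}\label{fine}
t'=t\,(1+O(n^{-53}))=t\,(1+o(\eta)).
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.} Apply (\ref{cal}) to the whole loop. The bracket equals $2\pi$, so by (\ref{F1})
\[
C^{-1}\eps^2\le\oint|z'|^2ds-2\pi+o(\eta).
\]
If $u$ and $v$ have speed at most $t(1-\kappa\eta)$, then by (\ref{fine}) the right side is negative for large $n$. This proves the second assertion of the lemma.

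In general $|z'|\le1+2\eta$, so $\eps^2\le C\eta$. By (\ref{F1}), $\|\nu\|_\infty\le C\eta$. These constants are absolute; in particular they do not involve $\Lambda$. Now apply (\ref{cal}) to each half of the loop. It shows that $\varphi$ increases by at most $\pi+C\eta$ on each. The two increments add up to $2\pi$, so each is within $C\eta$ of $\pi$.

Let $\sigma'=\varphi(0)$. By (\ref{fine}), the curve $R_{\sigma'}z^{\sigma'}$ formed from $u$ differs from the first half of our loop by the translation $\nu(0)$ and a change of scale of size $o(\eta)$. Consequently
\[
|z^{\sigma'}(\pi)-\Gamma(\pi)|\le C_0\eta,\qquad\Big|\int_{z^{\sigma'}}\omega^\pm\Big|\le(C_0\eta)^2,
\]
with $C_0\ge1$ absolute. We take $\Lambda=2C_0$.

Moreover $z^{\sigma'}$ is within $O(n^{-20})$ of $\alpha$ in $H^1$, so the left sides of (U1) are $O(n^{-20})$. Finally take $y_0=c_*$, which is the initial value of $y$ in our gauge. Then $|y_0|=1+o(1)$, and by (\ref{F2}) and (\ref{fine}) the integrals in (U3) are $O(n^{-36})$. Hence $q\in U'$ for large $n$.
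\end{proof}

\end{document}
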